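\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\R^d}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\loc}{\textup{loc}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Gradient regularity for nonlocal equations]{Gradient regularity for the fractional $p$-Laplacian and for nonlocal equations with non-standard growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

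\begin{abstract}
We prove that fractional $p$-harmonic functions are locally of class $C^{1,\alpha}$ for every $p\in(1,\infty)$ and every $s\in(0,1)$. The result holds for nonlocal equations with $(p,q)$-Orlicz growth, without any relation between $p$, $q$, $s$ and the dimension. For $p>2/(1-s)$ we also find the optimal regularity of fractional $p$-harmonic functions: they are smooth if $p$ is an even integer, and otherwise they are of class $C^{p-1}$ and in general no better.
\end{abstract}

\subjclass[2020]{35B65, 35R11, 35J92, 45K05}
\keywords{Fractional $p$-Laplacian, non-standard growth, gradient regularity, improvement of flatness}
\maketitle

\section{Introduction}

This article is about the gradient of weak solutions to $\L u=0$, where
\begin{align}\label{eq:L}
\L u(x)=\textup{p.v.}\int_{\Rd}f\left(\frac{u(x)-u(y)}{|x-y|^s}\right)\frac{\mathrm{d}y}{|x-y|^{d+s}},
\end{align}
$d\geq1$ and $s\in(0,1)$. The function $f\colon\R\to\R$ is odd and continuous, and on $(0,\infty)$ it is positive, of class $C^3$, and satisfies
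\begin{align}\label{eq:f}
p-1\leq\frac{tf'(t)}{f(t)}\leq q-1,\qquad t^2|f''(t)|+t^3|f'''(t)|\leq\Lambda f(t)
\end{align}
for some $1<p\leq q<\infty$ and $\Lambda>0$. We call such a function admissible and refer to $d,s,p,q,\Lambda$ as the data. The choice $f(t)=|t|^{p-2}t$ gives the fractional $p$-Laplacian $(-\Delta_p)^s$. Other examples are $|t|^{p-2}t+|t|^{q-2}t$ and $|t|^{p-2}t\log(1+|t|)$.

H\"older continuity of solutions is known in great generality, see \cite{Sch26}. For the corresponding local equations the gradient is H\"older continuous as well \cite{Ura68,DiB83,Lie91}. We show that this remains true for \eqref{eq:L}.

\subsection*{Main results}

\begin{thm}\label{thm:main}
There are $\alpha\in(0,1)$ and $C>0$, depending only on the data, such that every locally bounded weak solution to $\L u=0$ in an open set $\Omega\subseteq\Rd$ belongs to $C^{1,\alpha}_\loc(\Omega)$. If moreover $u\in L^\infty(\Rd)$, then for any ball $B_R(x_0)\Subset\Omega$,
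\begin{align}\label{eq:main}
\|\nabla u\|_{L^\infty(B_{R/2}(x_0))}+R^\alpha[\nabla u]_{C^{0,\alpha}(B_{R/2}(x_0))}\leq\frac CR\|u\|_{L^\infty(\Rd)}.
\end{align}
\end{thm}

For the fractional $p$-Laplacian with $2\leq p<2/(1-s)$, $C^{1,\alpha}$-regularity is due to Giovagnoli, Jesus and Silvestre \cite{GJS25}. Theorem \ref{thm:main} covers both remaining ranges, $1<p<2$ and $p\geq2/(1-s)$. As far as we know, it is new in these ranges and for non-standard growth, and for $p\geq2/(1-s)$ even Lipschitz continuity is new.

Above the threshold $2/(1-s)$, fractional $p$-harmonic functions are much smoother than classical $p$-harmonic functions. We write $C^\lambda=C^{j,\tau}$ if $\lambda=j+\tau$ with an integer $j$ and $\tau\in(0,1]$.

\begin{thm}\label{thm:opt}
Let $p>2/(1-s)$ and let $u$ be a locally bounded weak solution to $(-\Delta_p)^su=0$ in $\Omega$. Then $u\in C^{p-1}_\loc(\Omega)$. If $p$ is an even integer, then $u\in C^\infty(\Omega)$. If $p$ is not an even integer, there is a bounded weak solution in $B_1$ that belongs to $C^\lambda_\loc(B_1)$ for no $\lambda>p-1$.
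\end{thm}

The exponent $\alpha$ comes from compactness and is not explicit, and we make no claim about the limit $s\to1$. For solutions that are unbounded outside $\Omega$ we prove regularity, but not an estimate in terms of the usual tail. The measurable coefficients and singular measures of \cite{Sch26} are not covered.

\subsection*{Strategy of the proof}
If we linearize $\L$ at an affine function of slope one, the jumps of length about $r$ have total intensity comparable to
\begin{align}\label{eq:k}
k(r)=f(r^{1-s})r^{-1-s}.
\end{align}
For $(-\Delta_p)^s$ this is an operator of order $2-p(1-s)$, which may be positive, zero or negative. For general $f$ the order may change sign infinitely often as $r\to0$. Moreover, if $p<2$, the linearized kernel may be infinite where $u(x)=u(y)$. Our argument therefore never uses the order. When short jumps are too weak to regularize, the long jumps take over: their contribution is nearly an affine function of $(x,u(x))$, and this forces $u$ itself to be nearly affine.

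There are three steps. The first is a Lipschitz estimate, obtained by doubling variables. Instead of estimating the good and the bad terms separately, we bound the bad terms at each scale by the good terms at the same scale. The second is an improvement of flatness, in which the equation is normalized by the total intensity of the long jumps. It gives $C^{1,\gamma}$-regularity of flat solutions with $\gamma$ close to $s$. This exponent is large enough to evaluate the equation pointwise, which leads to the third step, a strong maximum principle for directional derivatives. It shows that at each scale either the Lipschitz constant drops or the solution is flat.

\subsection*{Organization of the paper}
Section \ref{sec:pre} contains definitions and basic tools. The two-point estimate of Section \ref{sec:two} yields Lipschitz continuity in Section \ref{sec:lip}. Long jumps are analyzed in Section \ref{sec:long}, flat solutions in Section \ref{sec:flat}, and the maximum principle in Section \ref{sec:max}. Theorems \ref{thm:main} and \ref{thm:opt} are proved in Sections \ref{sec:proof} and \ref{sec:opt}.

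\subsection*{Background and related results}
H\"older continuity of fractional $p$-harmonic functions was proved in \cite{DKP16}. It was extended to Orlicz growth in \cite{CKW22,BKO23}, and to Orlicz growth with general interaction measures on doubling spaces by Schleef \cite{Sch26}, whose article is our starting point. Explicit H\"older exponents for $(-\Delta_p)^s$ were found in \cite{BLS18,GL24}. Biswas and Topp \cite{BT25} brought the method of Ishii and Lions \cite{IL90} to this operator and proved Lipschitz continuity for $sp>p-1$. Biswas and Sen \cite{BS25} extended this to $sp>p-2$, that is, $p<2/(1-s)$, and obtained all exponents below $sp/(p-2)$ otherwise. Gradient estimates for the parabolic equation are studied in \cite{GJS26}.

Several ideas below are borrowed. The doubling of variables comes from \cite{IL90,BT25}. The alternative between decay of the gradient and flatness is classical for the $p$-Laplacian and is also the scheme of \cite{GJS25}. Section \ref{sec:flat} is in the spirit of Savin's small perturbation theorem \cite{Sav07} and of Serra's blow-up argument \cite{Ser15}, and treats long jumps modulo polynomials as in \cite{DSV19}. Lemma \ref{lem:touch} is a version of the fact that weak solutions are viscosity solutions \cite{KKL19}.

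\section{Preliminaries}\label{sec:pre}

Constants $c,C>0$, and those implicit in $\asymp$, depend only on the data unless we indicate otherwise. We write $B_R=B_R(0)$, $\jb x=1+|x|$, $t_\pm=\max\{\pm t,0\}$ and $\delta_zu(x)=u(x)-u(x+z)$. The Lipschitz constant of $u$ on $B$ is $\Lip(u,B)$. A number is dyadic if it lies in $2^{\mathbb Z}$. We fix a smooth, radially non-increasing function $\chi$ with $\one_{B_1}\leq\chi\leq\one_{B_2}$ and set
\[
\chi_R=\chi(\cdot/R),\qquad\rho_R=\chi_{2R}-\chi_R.
\]
Thus $\rho_R\geq0$ is supported in $\{R\leq|z|\leq4R\}$.

\subsection{The growth function}
We always normalize $f(1)=1$. Set $\kappa=\min\{p-1,1/2\}$ and
\[
\psi(z,t)=f(t/|z|^s)\,|z|^{-d-s}.
\]
We also write $\psi(r,t)$ for this quantity when $|z|=r$. By \eqref{eq:f},
\begin{gather}
\lambda^qf(t)\leq f(\lambda t)\leq\lambda^\kappa f(t)\quad\text{for }\lambda\in[0,1],\ t\geq0,\label{eq:growth}\\
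\partial_t\psi\asymp\psi/t,\qquad|D_z^i\partial_t^j\psi|\leq C|\psi|\,|z|^{-i}|t|^{-j}\quad\text{for }t\neq0,\ i+j\leq3.\label{eq:der}
\end{gather}
These will be used without comment. Distinguishing the cases $a\leq|t|/2$ and $a>|t|/2$, we get
\begin{align}\label{eq:inc}
|\psi(z,t\pm a)-\psi(z,t)|\asymp a\,\frac{\psi(z,|t|+a)}{|t|+a}\quad\text{for }t\in\R,\ a>0.
\end{align}
For $\xi\neq0$ let $\Upsilon_\xi(z)=(|\xi\cdot z|/(|\xi||z|))^{\kappa-1}$, which is integrable on the unit sphere. By \eqref{eq:inc},
\begin{align}\label{eq:ang}
|\psi(z,\xi\cdot z+t)-\psi(z,\xi\cdot z)|\leq C(\mu+\mu^q)\Upsilon_\xi(z)\psi(z,|\xi||z|)\quad\text{if }|t|\leq\mu|\xi||z|.
\end{align}
Every sequence of normalized admissible functions has a subsequence that converges locally uniformly on $\R$ and in $C^2_\loc(\R\setminus\{0\})$. The limit satisfies \eqref{eq:growth}--\eqref{eq:ang}, with third derivatives understood weakly.

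\subsection{Weak solutions}
Let $F(t)=\int_0^tf$, and let $W^{s,F}(U)$ consist of the functions $u$ for which $\int_UF(|u|)$ and $\int_U\int_UF(|u(x)-u(y)|/|x-y|^s)|x-y|^{-d}\dd y\dd x$ are finite.

\begin{defi}
Let $u\in W^{s,F}_\loc(\Omega)\cap L^\infty_\loc(\Omega)$ have finite tail, that is, $\int_{\Rd}\psi(\jb y,|u(y)|)\dd y<\infty$. For $g\in L^\infty_\loc(\Omega)$, we say that $\L u=g$ weakly in $\Omega$ if
\[
\jb{\L u,\varphi}:=\frac12\iint\psi(z,\delta_zu(x))\,\delta_z\varphi(x)\dd z\dd x=\int g\varphi
\]
for all $\varphi\in W^{s,F}(\Rd)$ with compact support in $\Omega$.
\end{defi}

From now on, a \emph{solution} is a locally bounded weak solution to $\L u=0$ for some normalized admissible $f$, the data being fixed. This class is invariant under rotations, changes of sign, and the rescalings $\tilde u(x)=(u(x_0+rx)-t_0)/\lambda$. A rescaling replaces $f(t)$ by $f(\lambda r^{-s}t)/f(\lambda r^{-s})$ and multiplies a right-hand side by $r^s/f(\lambda r^{-s})$. For a sequence of solutions $u_n$ we write $f_n,\psi_n$ for the associated functions.

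We split $\L=\L^{<R}+\L^{>R}$ by inserting the factors $\chi_R(z)$ and $1-\chi_R(z)$. Then
\[
\L^{>R}u(x)=G_R(x,u(x)),\qquad G_R(x,t)=\int(1-\chi_R(y-x))\,\psi(y-x,t-u(y))\dd y.
\]

\subsection{Three tools}
The only regularity result that we quote is the Euclidean case of \cite[Theorem 1.1]{Sch26}, see also \cite{CKW22,BKO23}. It states that locally bounded weak solutions of the homogeneous equation are locally H\"older continuous, even if the integrand in \eqref{eq:L} is multiplied by a symmetric measurable coefficient $a(x,y)\asymp1$. For a solution in $B_2$ it gives $[u]_{C^{0,\alpha_0}(B_{1/4})}\leq C\|u\|_{L^\infty(\Rd)}$, where $\alpha_0>0$ and $C$ depend on the data and the bounds for $a$. We always use the continuous representative.

\begin{lemma}\label{lem:holder}
Let $|v|\leq A$ in $B_4$, $v=0$ outside $B_4$, and $|\L v|\leq A$ weakly in $B_2$. Then $[v]_{C^{0,\alpha_0}(B_{1/4})}\leq C$, where $\alpha_0>0$ and $C$ also depend on $A$.
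\end{lemma}

\begin{proof}
Take disjoint unit balls $D_\pm\subseteq B_{10}\setminus B_4$ and set $w=v+(A+1)(\one_{D_+}-\one_{D_-})$. For $x\in B_2$ let
\[
I_\pm(x)=\int_{D_\pm}\psi(y-x,A+1\mp v(x))\dd y,\qquad g(x)=\L v(x)-\int_{D_+\cup D_-}\psi(y-x,v(x))\dd y.
\]
Put $a(x,y)=a(y,x)=(1+g_\pm(x))/I_\pm(x)$ for $x\in B_2$, $y\in D_\pm$, and $a=1$ elsewhere. Then $a\asymp1$, and $w$ solves the homogeneous equation with coefficient $a$ in $B_2$.
\end{proof}

\begin{lemma}\label{lem:touch}
Let $u$ be a solution in $B_{2r}(x_0)$, $\xi\neq0$ and $\mu\in(0,1]$. Assume that $u(x_0+z)\leq u(x_0)+\xi\cdot z+\mu|\xi||z|^2/r$ for $|z|<r$. Then
\[
\int_{|z|>r}\psi(z,\delta_zu(x_0))\dd z\leq C\mu f(|\xi|r^{1-s})r^{-s}.
\]
\end{lemma}

\begin{proof}
We may assume $x_0=0$ and $u(0)=0$. Let $\phi(x)=\xi\cdot x+2\mu|\xi||x|^2/r$ and $\varphi=(u-\phi+\eps)_+\one_{B_r}$. Then $\int\varphi>0$, and the support of $\varphi$ shrinks to $0$ as $\eps\to0$. Fix $r'<r$. For small $\eps$ and $|z|<r'$, monotonicity gives $\psi(z,\delta_zu)\delta_z\varphi\geq\psi(z,\delta_z\phi)\delta_z\varphi$. Since $\psi$ is odd in $t$, these $z$ contribute to $\jb{\L u,\varphi}$ at least
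\[
\int\varphi(x)\int_{|z|<r'}\big[\psi(z,\delta_z\phi(x))-\psi(z,-\nabla\phi(x)\cdot z)\big]\dd z\dd x\geq-C\mu f(|\xi|r^{1-s})r^{-s}\int\varphi,
\]
where we used \eqref{eq:ang}. The function $x\mapsto\int_{|z|>r'}\psi(z,\delta_zu(x))\dd z$ is continuous at $0$. Divide by $\int\varphi$, and let $\eps\to0$ and then $r'\to r$.
\end{proof}

The last tool is the pointwise inequality behind Caccioppoli estimates.

\begin{lemma}\label{lem:cut}
Let $Y\colon\R\to\R$ be non-decreasing, $Y(0)=0$, and $Y^*(t)=\max\{Y(t),-Y(-t)\}$. Let $|w_1|,|w_2|\leq\theta$ and $\zeta_1,\zeta_2\in[0,1]$ with $\bar\zeta=\max\{\zeta_1,\zeta_2\}>0$. Then, with $b=(q+1)\theta|\zeta_1-\zeta_2|$,
\[
Y(w_1-w_2)\big(w_1\zeta_1^{q+1}-w_2\zeta_2^{q+1}\big)\geq\tfrac12\bar\zeta^{q+1}Y(w_1-w_2)(w_1-w_2)-\bar\zeta^q\,b\,Y^*(2b/\bar\zeta).
\]
\end{lemma}

\begin{proof}
The second factor on the left differs from $\bar\zeta^{q+1}(w_1-w_2)$ by at most $\bar\zeta^qb$. If $|w_1-w_2|\geq2b/\bar\zeta$, this is at most $\frac12\bar\zeta^{q+1}|w_1-w_2|$. Otherwise $|Y(w_1-w_2)|\leq Y^*(2b/\bar\zeta)$.
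\end{proof}

For an affine function $\ell$ we write $\|\ell\|=|\ell(0)|+|\nabla\ell|$. There is always a unit ball in $B_3$ on which $\ell$ has one sign and $|\ell|\geq\|\ell\|$.

\section{A two-point estimate}\label{sec:two}

In this section $u(0)=0$, $h\in\Rd\setminus\{0\}$, $H=|h|$ and $a=u(h)>0$. The integrand of $\L u(h)-\L u(0)$ is
\begin{align}\label{eq:P}
P(z)=\psi(z,u(z))-\psi(z,u(z)-D(z)),\qquad D(z)=a-u(z+h)+u(z).
\end{align}
It has the sign of $D(z)$. We first estimate its negative part.

\begin{lemma}\label{lem:loss}
Let $\lambda\in(0,1]$ and $Q(z)=\psi(z,u(z+h))-\psi(z,u(z+h)-a)$. If $D(z)\geq-\lambda a$, then $P_-(z)\leq C\lambda^\kappa Q(z)$. If $D\geq-\lambda a$ in $B_{4R}$ and $R\geq2H$, then
\[
\int\rho_RP_-\leq C\lambda^\kappa\left(\int\rho_RP_++\frac HR\int_{R/2<|z|<5R}\psi(z,|u(z)|)\dd z\right).
\]
\end{lemma}

\begin{proof}
With $t=u(z+h)-a$, we obtain from \eqref{eq:inc}
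\[
P_-(z)\leq\psi(z,t)-\psi(z,t-\lambda a)\leq C\lambda a\left(\frac{|t|+\lambda a}{|t|+a}\right)^{\kappa-1}\frac{\psi(z,|t|+a)}{|t|+a}\leq C\lambda^\kappa Q(z).
\]
The second claim follows from the first, from \eqref{eq:der}, and from the identity
\[
\int\rho_R(Q-P)=\int\big[\rho_R(z-h)\psi(z-h,u(z))-\rho_R(z)\psi(z,u(z))\big]\dd z.\qedhere
\]
\end{proof}

Set $\beta=\frac{(1-s)\kappa}{4q(q+2)}<\frac\kappa2$ and $\omega(t)=t-\frac14t^{1+\beta}$ for $t\in[0,1]$.

\begin{lemma}[Two-point estimate]\label{lem:two}
There is $r_0\in(0,1)$, depending only on the data, such that the following holds for $r\leq r_0$. Let $u$ be a solution in $B_{3r}$, and let $\Theta\in C^2(B_r)$ be positive with $r|\nabla\Theta|+r^2|D^2\Theta|\leq r^{1/2}\Theta(0)$. Assume that $H\leq2^{-12}r$ and that
\[
u(x)-u(y)-\Theta(y)\omega(|x-y|),\qquad|y|<r,\ |x-y|\leq r,
\]
attains a nonnegative maximum at $(x,y)=(h,0)$. Then
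\[
G_{r/8}(h,a)-G_{r/8}(0,0)\leq CHr^{-q-2}f\Big(\sup_{B_r}|u|\Big).
\]
\end{lemma}

\begin{proof}
Let $m_0\geq0$ be the maximum, so that $a=m_0+\Theta(0)\omega(H)$. For $|z|<r$ we have $\Theta(z)\leq(1+|z|^{1/2})\Theta(0)$. For $2\leq N\leq r/H$ we have $\omega(NH)\leq(1-c(NH)^\beta)N\omega(H)$ and $m_0\leq Nm_0/2$. Hence maximality gives, for such $z$ and $N$,
\begin{gather}
D(z)\geq-|z|^{1/2}a,\qquad|u(z)|\leq Ca(1+|z|/H),\label{eq:two1}\\
u(z+Nh)-u(z)\leq(1+|z|^{1/2})(1-c(NH)^\beta)Na.\label{eq:two2}
\end{gather}
We will absorb the errors into $\Gamma=\int_{|z|>H}\chi_{r/8}P_+$. Let $W=f(a/H^s)H^{-s}$.

\emph{Step 1: a lower bound for $\Gamma$.} For $3H\leq|z|\leq4H$ and small $r_0$, \eqref{eq:two2} with $N=2$ gives $D(z)+D(z+h)\geq cH^\beta a$. So $D\geq cH^\beta a$ on a subset of $\{2H\leq|z|\leq5H\}$ of measure at least $cH^d$. There $|u|\leq Ca$, and \eqref{eq:inc} yields $P\geq cH^{q\beta}\psi(H,a)$. Therefore $\Gamma\geq cH^{q\beta}W$.

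\emph{Step 2: short jumps.} Let $\tau=H^{\kappa/(2q+4)}$, so that $\tau^{1-s}=H^{2q\beta}$. Up to additive constants, $u$ is touched from above at $h$ by $\Theta(0)\omega(|x|)$, and $-u$ is touched from above at $0$ by $\Theta(y)\omega(|h-y|)$. Within distance $H/2$ of the contact points, both functions have gradient of size comparable to $\Theta(0)\leq Ca/H$ and Hessian bounded by $C\Theta(0)/H$. We apply Lemma \ref{lem:touch} twice, with radius $\tau H$ and $\mu=C\tau$, and obtain
\[
\int_{|z|>\tau H}P\leq C\tau^{1-s}W\leq CH^{q\beta}\Gamma.
\]
Moreover, by \eqref{eq:two1} and the first part of Lemma \ref{lem:loss},
\[
\int_{\tau H<|z|<64H}P_-\leq CH^{\kappa/2}\int_{|z|>\tau H}\psi(z,a)\dd z\leq CH^{\kappa/2}\tau^{-q-1}W=C\tau W\leq CH^{q\beta}\Gamma.
\]

\emph{Step 3: a gain at every scale.} We claim that, for $16H\leq R\leq r/64$,
\begin{align}\label{eq:gain}
\frac HR\int_{R/2<|z|<5R}\psi(z,|u(z)|)\dd z\leq CR^{-\beta}\int_{R/4<|z|<6R}P_+.
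\end{align}
Let $N=\lfloor R/(4H)\rfloor$. It suffices to show that, for $R/2<|z|<5R$,
\begin{align}\label{eq:gainpt}
\psi(z,|u(z)|)\leq CR^{-\beta}\sum_{|j|\leq N}P_+(z+jh).
\end{align}
Suppose that $T=u(z)>0$. Put $U_j=u(z+jh)$ and $I_j=\{t\mid U_{j+1}-a\leq t\leq U_j\}$ for $0\leq j<N$. Then $P_+(z+jh)\asymp\int_{I_j}\partial_t\psi(z,t)\dd t$. By \eqref{eq:two1} and \eqref{eq:two2} we have $|U_j|\leq CNa$ and
\[
\sum_j|I_j|\geq Na-(U_N-U_0)\geq cR^\beta Na.
\]
If $U_{j+1}-a\geq T/2$ for all $j$, then $\partial_t\psi(z,t)\geq c\psi(z,T)/(Na)$ on each $I_j$, and \eqref{eq:gainpt} follows. Otherwise the $I_j$ cover $(T/2,T)$, because any $t$ in this interval lies in $I_j$ for the first $j$ with $U_{j+1}-a<t$. The sum in \eqref{eq:gainpt} is then at least $c\psi(z,T)$. If $u(z)<0$, the same argument applies with $U_j=a-u(z-jh)$, $T=U_0\geq|u(z)|$, and $P(z-(j+1)h)$ in place of $P(z+jh)$.

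\emph{Step 4: conclusion.} Write $\chi_{r/8}=\chi_{R_*}+\sum_R\rho_R$, where $R$ runs through $r/16,r/32,\ldots,R_*$ and $R_*\in[16H,32H)$. Apply Lemma \ref{lem:loss} with $\lambda=(4R)^{1/2}$ to each $\rho_R$, and use \eqref{eq:gain} except for the two largest values of $R$. The annuli in \eqref{eq:gain} have bounded overlap and lie in $\{H<|z|<r/8\}$. Hence
\[
\sum_R\int\rho_RP_-\leq Cr^{\kappa/2-\beta}\Gamma+CHr^{-q-2}f\Big(\sup_{B_r}|u|\Big).
\]
Together with Step 2, this gives
\[
\int(1-\chi_{r/8})P=\int_{|z|>\tau H}P-\int_{|z|>\tau H}\chi_{r/8}P\leq\big(Cr^{q\beta}+Cr^{\kappa/2-\beta}-1\big)\Gamma+CHr^{-q-2}f\Big(\sup_{B_r}|u|\Big).
\]
The left-hand side equals $G_{r/8}(h,a)-G_{r/8}(0,0)$, and the coefficient of $\Gamma$ is negative for small $r_0$.
\end{proof}

\section{Lipschitz continuity}\label{sec:lip}

To use Lemma \ref{lem:two}, we need the growth of $G_R$ in $t$ to control its variation in $x$. The next lemma provides this.

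\begin{lemma}\label{lem:mass}
Let $v$ be a solution in $B_{16}$ with $|v(x)|\leq6(1+|x|^2)$ in $\Rd$ and $\theta=\sup_{B_4}|v|>0$. Set
\[
m=\int_{\Rd}\frac{\psi(\jb y,|v(y)|)}{1+|v(y)|}\dd y,\qquad g(x)=\int_{|y|>16}\psi(y-x,v(y))\dd y.
\]
Then $f(\theta)+\|\nabla g\|_{L^\infty(B_8)}\leq Cm$.
\end{lemma}

\begin{proof}
We have $\int_{B_{16}}f(|v|)\leq Cm$. The growth assumption gives, in $B_8$,
\begin{align}\label{eq:useA}
|D^2g|\leq C\int_{|y|>16}\psi(y,|v|)|y|^{-2}\dd y\leq Cm.
\end{align}
Let $\ell$ be the first order Taylor polynomial of $g$ at $0$ and $\bar v=v\one_{B_{16}}$. In $B_8$,
\[
\L\bar v(x)=\int_{|y|>16}\big[\psi(y-x,v(x))+\psi(y-x,v(y)-v(x))\big]\dd y.
\]
Thus \eqref{eq:inc} and \eqref{eq:useA} imply
\begin{align}\label{eq:vbar}
|\L\bar v-\ell|\leq C(f(|v|)+m)\quad\text{in }B_8.
\end{align}
Replacing $v$ by $-v$ if necessary, we may assume $\ell\geq\|\ell\|$ on a unit ball $B\subseteq B_3$. Let $\zeta$ be a standard cutoff function for $B$ and $\varphi=(2\theta-v)\zeta^{q+1}\geq0$, so that $\int\varphi\asymp\theta$. Lemma \ref{lem:cut}, with $Y=\psi(z,\cdot)$ and $w=v-2\theta$, gives $\jb{\L^{<1/2}\bar v,\varphi}\leq C\theta f(\theta)$. Also $|\L^{>1/2}\bar v|\leq C(f(\theta)+m)$ in $B$. Hence
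\begin{align}\label{eq:ell}
\|\ell\|\leq C(f(\theta)+m).
\end{align}
It remains to show $f(\theta)\leq Cm$.

Let $\eta(x)=\min\{1,5-|x|\}$, and let $x_0$ maximize $\eta^{(d+q+1)/\kappa}|v|$ in $\overline{B_5}$. Set $T=|v(x_0)|$ and $r=\eta(x_0)/8$. Then $\theta\leq T$, $f(\theta)\leq Cr^{d+q+1}f(T)$, and $|v|\leq CT$ in $B_{4r}(x_0)$. If $r^{d+q+1}f(T)\leq m$, we are done. Otherwise \eqref{eq:vbar} and \eqref{eq:ell} show that $\tilde v=v\one_{B_{4r}(x_0)}$ satisfies
\[
|\L\tilde v|\leq Cf(T/r^s)r^{-s}+Cr^{-d-q-1}m\leq Cf(T/r^s)r^{-s}\quad\text{in }B_{2r}(x_0).
\]
Lemma \ref{lem:holder}, applied to $\tilde v(x_0+r\,\cdot)/T$, gives $|v|\geq T/2$ in $B_{cr}(x_0)$. So $m\geq cr^df(T)\geq cf(\theta)$.
\end{proof}

\begin{prop}\label{prop:lip}
If $u$ is a solution in $B_{16}$ and $|u(x)|\leq1+|x|^2$ in $\Rd$, then $\Lip(u,B_1)\leq C$.
\end{prop}

\begin{proof}
Let $\eta(y)=1-|y|^2/4$ and $\Theta=L\eta^{-2(d+q+2)}$ in $B_2$. We show that, for large $L$,
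\[
u(x)-u(y)-\Theta(y)\omega(|x-y|)\leq0\quad\text{for }y\in B_2,\ |x-y|\leq1.
\]
Suppose that the supremum is positive. By uniform continuity, $|x-y|$ stays away from zero along a maximizing sequence, so $\Theta(y)$ stays bounded. Thus the supremum is attained at some pair $(y_0+h,y_0)$ with $H=|h|>0$. Set $v=u-u(y_0)$ and $a=v(y_0+h)$. Then $\frac34\Theta(y_0)H\leq a\leq C$.

Let $r=c_0\eta(y_0)^2$. If $c_0$ is small and $L$ is large in terms of $c_0$, then Lemma \ref{lem:two} applies around $y_0$. Let $G=G_{r/8}$ and $m>0$ be associated with $v$. By Lemmas \ref{lem:two} and \ref{lem:mass},
\[
G(y_0+h,a)-G(y_0,0)\leq CHr^{-q-2}m.
\]
Splitting the integral at $|y|=16$, we get $|\nabla_xG(x,0)|\leq Cr^{-d-q-2}m$ in $B_3$ from Lemma \ref{lem:mass}. Finally, \eqref{eq:inc} and Lemma \ref{lem:mass} give, for $x=y_0+h$ and small $c_0$,
\[
G(x,a)-G(x,0)\geq ca\int_{|y-x|>r}\frac{\psi(\jb y,|v|)}{1+|v|}\dd y\geq ca\big(m-Cr^df(\theta)\big)\geq\frac c2am.
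\]
Altogether $a\leq CHr^{-d-q-2}$, so $L\leq Cc_0^{-d-q-2}$. This is false for large $L$.
\end{proof}

\section{Long jumps}\label{sec:long}

Fix $\nu=\min\{1-s,s/4\}$ and $\gamma$ with $\max\{s/2,\,s-\kappa(1-s)\}<\gamma<s$. We will use the norm $\|w\|_*=\|\jb x^{-1-\gamma}w\|_{L^\infty(\Rd)}$ and the growth condition
\begin{align}\label{eq:G}
|u(x)|\leq A\jb x^{1+\nu}\quad\text{in }\Rd.\tag{G}
\end{align}
In Sections \ref{sec:long}--\ref{sec:max}, constants may also depend on $A\geq1$. Since $\nu<\gamma$, a locally uniformly convergent sequence that satisfies \eqref{eq:G} converges in $\|\cdot\|_*$. The intensity of the long jumps of $u$ is measured by
\[
\M=\int_{\Rd}\frac{\psi(\jb y,V(y))}{V(y)}\dd y,\qquad V(y)=\jb y^s+|u(y)|.
\]
We have $c\leq\M<\infty$, but there is no uniform upper bound.

Split $f=f^\flat+f^\sharp$, where $f^\flat(t)=f(t)\chi(te_1)$. Then $f^\sharp\in C^3(\R)$ is odd and non-decreasing and vanishes on $[-1,1]$, while $f^\flat$ is supported in $[-2,2]$ and $(f^\flat)'\geq-C$. We split $\psi$ and $G_R$ accordingly. For $S\geq1$, $S\leq|z|\leq4S$ and $|t|\leq10S$,
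\begin{align}
|\partial_t\psi^\flat(z,t)|&\leq CS^{-d-2s}|t/S^s|^{\kappa-1}\one_{\{|t|\leq8S^s\}},\label{eq:flat}\\
|D^3_{z,t}(\rho_S\psi^\sharp)(z,t)|&\leq C\psi(S,|t|)|t|^{-3}\one_{\{|t|\geq S^s\}}\leq CS^{-d}k(|t|)\,t^{-2}\one_{\{|t|\geq S^s\}},\label{eq:sharp}
\end{align}
with $k$ from \eqref{eq:k}. The integrals of the right-hand sides over $|t|\leq10S$ are at most $CS^{-d-s}$ and $CS^{-d-s}\sup_{[1,S]}k$, respectively.

\begin{lemma}\label{lem:long}
Let $u$ have finite tail and satisfy \eqref{eq:G}. For $R\geq1$ set $M_R=\partial_tG_R^\sharp(0,0)$.
\begin{enumerate}
\item[(a)] We have $\max\{0,c\M-C_R\}\leq M_R\leq C\M$.
\item[(b)] For $|x|,|t|\leq R^s/2$ we have $|D^2_{x,t}G_R^\sharp|\leq CR^{-s}\M$. Moreover $|G_R^\flat|+|\nabla_xG_R^\flat|\leq CR^{-s}$, and $G_R^\flat(x,t)+CR^{-s}t$ is non-decreasing in $t$.
\item[(c)] Let $u=e\cdot x+\eps w$ with $|e|=1$, $\eps\in(0,1]$ and $\|w\|_*\leq1$. There are affine functions $\ell_R$ such that, for every $\varrho\geq1$ and all $R$ larger than some $R_\varrho$,
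\[
|\eps^{-1}\L^{>R}u-M_Rw-\ell_R|\leq C_\varrho R^{\gamma-s}\M\quad\text{in }B_\varrho.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The integrand of $M_R$ is nonnegative and at most $C\psi(\jb y,V)/V$. It is comparable to this quantity where $|y|\geq2R$ and $|u|\geq2|y|^s$. The remaining set contributes at most $C_R$ to $\M$.

(b) On the support of the integrand of $G_R^\sharp$ we have $|t-u(y)|\geq|y-x|^s\geq R^s$. Hence $|y-x|\asymp\jb y$ and $|t-u(y)|\asymp|u(y)|\asymp V(y)$ there. Since $\nu\leq1-s$, condition \eqref{eq:G} gives
\begin{align}\label{eq:useB}
|D^2G_R^\sharp|\leq C\int_{\{|y|>R/2,\ |u|\geq cV\}}\psi(\jb y,V)\big(V^{-2}+\jb y^{-2}\big)\dd y\leq CR^{-s}\M.
\end{align}
The claims about $G_R^\flat$ follow from $|f^\flat(t)|+|t(f^\flat)'(t)|\leq C$ and $(f^\flat)'\geq-C$.

(c) Let $x\in B_\varrho$. By (b), $G_R^\sharp(x,u(x))-G_R^\sharp(x,e\cdot x)$ differs from $\eps M_Rw(x)$ by at most $C_\varrho\eps R^{-s}\M$. Let $\eps\ell_R$ be the first order Taylor polynomial of $x\mapsto G_R^\sharp(x,e\cdot x)$ at $0$. Write $G_R=\sum_ST_S$, where $S=R,2R,4R,\ldots$ and $T_S=G_S-G_{2S}$ is the part with the factor $\rho_S$. It suffices to prove
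\begin{align}\label{eq:piece}
|T_S^\flat(x,u(x))|+\big|D_x^2[T_S^\sharp(x,e\cdot x)]\big|\leq C\mu S^{-s}\M,\qquad\mu=\eps S^\gamma.
\end{align}
Let $c_1>0$ be small. If $\mu\geq c_1$, then \eqref{eq:piece} follows from (b). Suppose that $\mu<c_1$. For $1\leq t\leq S$ we then have $V\asymp t$ on $\{t\leq e\cdot y\leq|y|\leq2t\}$, and thus
\begin{align}\label{eq:kM}
\sup_{[1,S]}k\leq C\M.
\end{align}
By oddness, both terms in \eqref{eq:piece} vanish if $u(y)$ is replaced by $e\cdot y$. This replacement changes the argument $t$ of $\psi$ by at most $C\mu S$. So each term is bounded by
\[
\int_{B_{5S}}\int_{|t-e\cdot(x-y)|\leq C\mu S}\Xi(t)\dd t\dd y\leq C\mu S^d\int_{|t|\leq10S}\Xi(t)\dd t,
\]
where $\Xi$ is the right-hand side of \eqref{eq:flat} or \eqref{eq:sharp}. With \eqref{eq:kM}, this proves \eqref{eq:piece}.
\end{proof}

\section{Improvement of flatness}\label{sec:flat}

We will use Wiener's lemma in the convolution algebra $\mathcal A=L^1(\Rd,\jb x^{1+\gamma}\dd x)$, see \cite{RS00}. It states that if $\Psi\in\mathcal A$ and $\hat\Psi(\xi_0)\neq0$, then every Schwartz function whose Fourier transform is supported sufficiently close to $\xi_0$ belongs to $\Psi*\mathcal A$.

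\begin{lemma}\label{lem:comp}
Let $|e|=1$ and $\eps_n\to0^+$. Let $u_n=e\cdot x+\eps_nw_n$ be solutions in $B_n$ that satisfy \eqref{eq:G} and $\|w_n\|_*\leq1$. Then a subsequence of $w_n$ converges locally uniformly to an affine function.
\end{lemma}

\begin{proof}
Along a subsequence, $f_n\to f$, $w_n\to w$ weakly-$*$ in $L^\infty_\loc$, and $1/\M_n\to\vartheta\in[0,\infty)$. Set
\[
Y_n(z,t)=\frac{\psi_n(z,-e\cdot z+\eps_nt)-\psi_n(z,-e\cdot z)}{\eps_n},\qquad K(z)=\partial_t\psi(z,e\cdot z).
\]
The kernel $K$ is even and positive almost everywhere. By \eqref{eq:ang},
\begin{align}\label{eq:Y}
Y_n^*(z,\lambda|z|)\leq C(\lambda+\lambda^q)\Upsilon_e(z)\psi_n(z,|z|),\qquad\int_{B_r}|z|\Upsilon_e(z)\psi_n(z,|z|)\dd z\leq Cr^{1-s}
\end{align}
for $\lambda>0$ and $r\leq1$. In particular $\int_{B_1}|z|^2K<\infty$, and by dominated convergence
\begin{align}\label{eq:Yconv}
\sup_{|t|\leq T}|Y_n(z,t)-K(z)t|\to0\quad\text{in }L^1_\loc(\Rd\setminus\{0\})\text{ for every }T.
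\end{align}

\emph{Step 1: the limit equation.} Let $\varrho\geq4$, let $R\geq R_\varrho$ be dyadic, and let $n$ be large. Linear functions are annihilated by $\L^{<R}$. So Lemma \ref{lem:long}(c) gives, for test functions supported in $B_\varrho$,
\begin{align}\label{eq:weakw}
\left|\frac12\iint\chi_R(z)Y_n(z,\delta_zw_n)\,\delta_z\varphi+\int(M_{R,n}w_n+\ell_{R,n})\varphi\right|\leq C_\varrho R^{\gamma-s}\M_n\|\varphi\|_{L^1}.
\end{align}
Take $\varphi=(w_n+t)\zeta^{q+1}$ with a cutoff function $\zeta$. By Lemma \ref{lem:cut} and \eqref{eq:Y}, the first term is at least
\[
\frac14\iint\chi_R(z)\zeta(x)^{q+1}Y_n(z,\delta_zw_n)\,\delta_zw_n-C_{R,\zeta,t}.
\]
First let $\zeta$ be supported in a unit ball in $B_3$ on which $\pm\ell_{R,n}\geq\|\ell_{R,n}\|$, and take $t=\pm17$. As $|w_n|\leq16$ in $B_3$, we get $\|\ell_{R,n}\|\leq C_R\M_n$. Then take $t=0$ to get
\[
\int_{B_{\varrho-1}}\int_{B_1}Y_n(z,\delta_zw_n)\,\delta_zw_n\dd z\dd x\leq C_{R,\varrho}\M_n.
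\]
Here $\varrho$ is arbitrary. Now let $\varphi\in C_c^\infty(B_\varrho)$. Since $|z||Y_n(z,t)|\leq\lambda^{-1}Y_n(z,t)t+|z|Y_n^*(z,\lambda|z|)$, the jumps with $|z|<r\leq1$ contribute at most $C_\varphi(\lambda^{-1}+\lambda^qr^{1-s})\M_n$ to \eqref{eq:weakw}, for any $\lambda\geq1$. For the other jumps we use \eqref{eq:Yconv}. Along a diagonal subsequence, $M_{R,n}/\M_n\to\bar M_R\in[0,C]$ and $\ell_{R,n}/\M_n\to\bar\ell_R$, and we arrive at
\begin{align}\label{eq:limit}
\left|\vartheta\int w\,L_R\varphi+\int(\bar M_Rw+\bar\ell_R)\varphi\right|\leq C_\varrho R^{\gamma-s}\|\varphi\|_{L^1},\qquad L_R\varphi=\textup{p.v.}\int\chi_R(z)K(z)\,\delta_z\varphi\dd z.
\end{align}
If $\vartheta=0$, then $\bar M_R\geq c$ by Lemma \ref{lem:long}(a).

\emph{Step 2: $w$ is affine.} Let $\varphi=\Delta\phi$ with $\phi\in C_c^\infty(\Rd)$ even. Suppose that $\vartheta>0$, and split $K=K^\flat+K^\sharp$. By \eqref{eq:kM}, $k$ is bounded on $[1,\infty)$. So \eqref{eq:flat} and \eqref{eq:sharp} give
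\[
\|\rho_SK^\flat\|_{L^1}+\|D^2(\rho_SK^\sharp)\|_{L^1}\leq CS^{-1-s},\qquad\text{hence}\qquad\|(\rho_SK)*\varphi\|_{\mathcal A}\leq C_\phi S^{\gamma-s}.
\]
Moreover $\int_{|z|>1}K^\sharp\leq C/\vartheta$ by Fatou's lemma, so $\int_{|z|>1}K<\infty$. Summing over dyadic $S$, we see that $L_R\varphi$ converges in $\mathcal A$ as $R\to\infty$.

For any $\vartheta\geq0$, let $R\to\infty$ along a sequence with $\bar M_R\to\bar M$. Then $\vartheta L_R\varphi+\bar M_R\varphi\to\Psi$ in $\mathcal A$, where
\[
\hat\Psi(\xi)=-|\xi|^2\hat\phi(\xi)\left(\bar M+\vartheta\int(1-\cos(\xi\cdot z))K(z)\dd z\right)
\]
and the last term is absent if $\vartheta=0$. Applying \eqref{eq:limit} to the translates of $\varphi$, we get $w*\Psi=0$. Given $\xi_0\neq0$, we can choose $\phi$ with $\hat\Psi(\xi_0)\neq0$. By Wiener's lemma, $\hat w$ vanishes near $\xi_0$. Thus $w$ is a polynomial, and it is affine because $\|w\|_*\leq1$.

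\emph{Step 3: uniform convergence.} Now $\int wL_R\varphi=0$, so \eqref{eq:limit} says that $|\bar M_Rw+\bar\ell_R|\leq C_\varrho R^{\gamma-s}$ in $B_\varrho$. Suppose that $(w_n-w)(x_n)\geq\sigma_0>0$ along a subsequence, with $x_n$ bounded. In the rest of the proof, $C'$ may depend on this sequence, but not on $n,r,R$. For a large constant $C''$, the function $w_n-w-C''|x-x_n|^2$ attains its maximum over $\overline{B_2(x_n)}$ at some $y_n\in B_1(x_n)$. We may assume that $y_n$ converges and $(w_n-w)(y_n)\to\sigma\geq\sigma_0$. For $r<1$, Lemma \ref{lem:touch} applies to $u_n$ at $y_n$ with $\mu=C'\eps_nr$. Together with Lemma \ref{lem:long}(c) it gives
\[
\int_{|z|>r}\chi_RY_n(z,\delta_zw_n(y_n))\dd z+M_{R,n}w_n(y_n)+\ell_{R,n}(y_n)\leq C'r^{1-s}+C'R^{\gamma-s}\M_n.
\]
Divide by $\M_n$ and let $n\to\infty$, using \eqref{eq:Yconv}, the weak convergence and the evenness of $K$. We obtain
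\[
\sigma\left(\vartheta\int_{|z|>r}\chi_RK+\bar M_R\right)\leq C'\vartheta r^{1-s}+C'R^{\gamma-s}.
\]
This is impossible for small $r$ and large $R$. The same argument applies to $-u_n$.
\end{proof}

\begin{prop}\label{prop:flat}
There are $\eps_0>0$ and $R_0\geq2$, depending only on $A$ and the data, with the following property. If $u$ is a solution in $B_{R_0}$ that satisfies \eqref{eq:G} and $\|u-e\cdot x\|_*\leq\eps_0$ for some unit vector $e$, then $u\in C^{1,\gamma}(B_1)$ and $\|\nabla u\|_{C^{0,\gamma}(B_1)}\leq2$.
\end{prop}

\begin{proof}
Fix $x_0\in B_1$. Let $E(R)$ be the distance in $L^\infty(B_R(x_0))$ from $u$ to the affine functions, and let $\ell^R$ realize it. With $\eps=9\eps_0$, we have $E(R)\leq\eps R^{1+\gamma}$ for $R\geq1$. Suppose that this holds for all $R\geq r$, where $r\leq1$. Comparing the $\ell^R$ for consecutive radii $r,2r,4r,\ldots$, we find
\[
|\nabla\ell^r-e|\leq C_1\eps,\qquad|u(x)-\ell^r(x)|\leq C_1\eps(r+|x-x_0|)^{1+\gamma}\quad\text{in }\Rd.
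\]
For small $\eps$, the solution $\tilde u(x)=(u(x_0+rx)-\ell^r(x_0))/(r|\nabla\ell^r|)$ therefore satisfies $\|\tilde u-\tilde e\cdot x\|_*\leq2C_1\eps r^\gamma$ with $|\tilde e|=1$. It also satisfies \eqref{eq:G} with a constant independent of $r$. This follows from the last estimate for $r|x|\leq1$, and from \eqref{eq:G} for $u$ otherwise. By Lemma \ref{lem:comp}, if $\eps_0$ is small and $R_0$ is large, then $\tilde u$ is within $\eps r^\gamma/8$ of an affine function in $B_1$. So $E(r)\leq\eps r^{1+\gamma}/4$, and thus $E(R)\leq\eps R^{1+\gamma}$ for all $R\geq r/2$.

By induction this holds for all $R>0$ and all $x_0\in B_1$. Campanato's characterization of $C^{1,\gamma}$ gives $\|\nabla u-e\|_{C^{0,\gamma}(B_1)}\leq C\eps\leq1$.
\end{proof}

\section{A maximum principle for the gradient}\label{sec:max}

By the choice of $\gamma$, the number $\gamma'=\gamma-s+\kappa(1-s)$ is positive. The next lemma therefore makes the short jumps summable.

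\begin{lemma}\label{lem:short}
Let $U(0)=0$, $|\nabla U(0)|\geq1/2$ and $\|\nabla U\|_{C^{0,\gamma}(B_{1/2})}\leq3$. Let $\phi(z)=2y\cdot z+|z|^2$ with $|y|\leq1$. There is a dyadic $S_0>0$, depending only on the data, such that
\[
\left|\int\rho_S(z)\psi(z,U(z))\dd z\right|+\left|\int\rho_S(z)\,\partial_t\psi(z,U(z))\,\phi(z)\dd z\right|\leq CS^{\gamma'}\quad\text{for }S\leq S_0.
\]
\end{lemma}

\begin{proof}
Let $\xi=\nabla U(0)$ and note that $S^{1+\gamma}k(S)\leq S^{\gamma'}$. For the first integral, subtract the odd function $\psi(z,\xi\cdot z)$ and use \eqref{eq:ang} with $\mu=CS^\gamma$. In the second, substitute $z'=z+(U(z)-\xi\cdot z)\xi/|\xi|^2$. This is a diffeomorphism near $0$ with $U(z)=\xi\cdot z'$. On $B_{8S}$ we have $|z'-z|\leq CS^{1+\gamma}$, and the Jacobian is $1+O(S^\gamma)$. By \eqref{eq:der}, the integral differs from
\[
\int\rho_S(z')\,\partial_t\psi(z',\xi\cdot z')\,2y\cdot z'\dd z'=0
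\]
by at most $CS^{1+\gamma}\int_{S/2<|z'|<5S}\partial_t\psi(z',\xi\cdot z')\dd z'\leq CS^{1+\gamma}k(S)$.
\end{proof}

\begin{lemma}\label{lem:smp}
Let $R_n\to\infty$, and let $u_n$ be solutions in $B_{R_n}$ that satisfy \eqref{eq:G} and
\[
u_n(0)=0,\qquad\Lip(u_n,B_{R_n})\leq1,\qquad\|\nabla u_n\|_{C^{0,\gamma}(B_1)}\leq2.
\]
If $\nabla u_n(0)\to e$ with $|e|=1$, then $u_n\to e\cdot x$ locally uniformly.
\end{lemma}

\begin{proof}
We may assume that $f_n\to f$, that $u_n\to u$ locally uniformly, and that $\M_n$ has a limit in $(0,\infty]$. Then $\Lip(u,\Rd)\leq1$ and $\nabla u(0)=e$. Let $b_{R,n}=-\nabla_xG^\sharp_{R,n}(0,0)$. By Lemma \ref{lem:long}(b), for $1\leq\varrho\leq R^s/2$ and large $n$,
\begin{align}\label{eq:taylor}
|\L^{>R}u_n(x)-G^\sharp_{R,n}(0,0)-M_{R,n}u_n(x)+b_{R,n}\cdot x|\leq CR^{-s}\varrho^2\M_n\quad\text{in }B_\varrho.
\end{align}
Suppose that $\M_n\to\infty$. Test the equation with $\varphi=\partial_i\partial_j\phi$, where $\phi\in C_c^\infty(\Rd)$, and divide by $\M_n$. Since $\jb{\L^{<R}u_n,\varphi}$ is bounded in $n$, Lemma \ref{lem:long}(a) gives $|\int u\varphi|\leq C_\phi R^{-s}$ for all large $R$. So $u$ is affine and we are done. From now on $\M_n$ is bounded, and constants may depend on its bound.

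\emph{Step 1: $\sum_{j\geq0}k(2^j)<\infty$.} For $R\geq1$ let $\sigma_n=\sup_y|u_n(y)|/(R+|y|^2/R)$. Proposition \ref{prop:lip}, applied to $u_n(R\,\cdot)/(R\sigma_n)$, gives $|\nabla u_n(0)|\leq C\sigma_n$. By \eqref{eq:G} we can pass to the limit and find $y_R$ with $|u(y_R)|\geq c(R+|y_R|^2/R)$. As $|u(y)|\leq|y|$, it follows that $|y_R|\asymp R$ and $|u|\asymp R$ on a ball $B_{cR}(y_R)$. This ball contributes at least $ck(R)$ to the integral $\M$ of $u$. For dyadic $R$ the balls have bounded overlap, and the claim follows from Fatou's lemma.

\emph{Step 2: the long jumps have the right sign.} We claim that
\begin{align}\label{eq:sign}
\limsup_{R\to\infty}\,\limsup_{n\to\infty}\,(b_{R,n}\cdot e-M_{R,n})\leq0.
\end{align}
Let $\varrho=R^{s/2}$, let $\phi\geq0$ be a standard mollifier supported in $B_\varrho$, and test the equation with $\varphi=\partial_e\phi$. Since $\int\phi\,\partial_eu_n\leq1$, \eqref{eq:taylor} gives
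\[
\limsup_{n\to\infty}\,(b_{R,n}\cdot e-M_{R,n})\leq|\jb{\L^{<R}u,\varphi}|+CR^{-s/2},
\]
where $\L$ is formed with the limit $f$. The jumps with $|z|<\varrho$ contribute to $\jb{\L^{<R}u,\varphi}$ at most $C\varrho^{-2}\int_{B_\varrho}|z|\psi(z,|z|)\dd z\leq Ck(\varrho)$. As $\int\varphi=0$, the others contribute
\[
\int\varphi(x)\int_{|z|>\varrho}\chi_R(z)\big[\psi(z,\delta_zu(x))-\psi(z,\delta_zu(0))\big]\dd z\dd x.
\]
With $t=|u(z)|+\varrho\leq2|z|$, \eqref{eq:inc} bounds the bracket by
\[
C\varrho\,\psi(z,t)/t\leq C\varrho|z|^{-d-s}t^sk(t)\leq C\varrho|z|^{-d-s}\sum_{j\geq0,\ 2^j\varrho\leq|z|}(2^j\varrho)^sk(2^j\varrho).
\]
Since $\|\varphi\|_{L^1}\leq C/\varrho$, we get $|\jb{\L^{<R}u,\varphi}|\leq C\sum_{j\geq0}k(2^j\varrho)$. So \eqref{eq:sign} follows from Step 1.

\emph{Step 3: the maximum point.} Let $H_n=1/n$, $h_n=H_ne$ and $g_n(y)=(u_n(y+h_n)-u_n(y))/H_n$. Then $g_n\leq1$ on any fixed ball for large $n$, and $g_n(0)\to1$. Choose $\eta_n\to0^+$ with $1-g_n(0)=o(\eta_n)$, and let $y_n$ maximize $g_n-\eta_n|y|^2$ in $\overline{B_1}$. Then $y_n\to0$ and $g_n(y_n)\to1$. Define $a_n,D_n,P_n$ as in \eqref{eq:P} for the function $U_n=u_n(y_n+\cdot)-u_n(y_n)$ and the vector $h_n$. Thus
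\[
a_n=H_ng_n(y_n),\qquad D_n(z)=H_n\big(g_n(y_n)-g_n(y_n+z)\big).
\]

By Lemma \ref{lem:short}, the series $\sum_S\int\rho_S\psi_n(z,\delta_zu_n(x))\dd z$ over dyadic $S$ converges uniformly in a fixed neighborhood of $0$. Its sum is continuous and represents $\L u_n$, so it vanishes there. Hence $\sum_S\int\rho_SP_n=0$. For $|z|<1/2$ we have $D_n\geq-\eta_nH_n\phi_n$, where $\phi_n(z)=2y_n\cdot z+|z|^2$. Therefore
\[
P_n(z)\geq-\eta_nH_n\int_0^1\partial_t\psi_n\big(z,U_n(z)+\tau\eta_nH_n\phi_n(z)\big)\phi_n(z)\dd\tau,
\]
and Lemma \ref{lem:short} gives $\int\rho_SP_n\geq-C\eta_nH_nS^{\gamma'}$ for $S\leq S_0$. For large $R$, Lemma \ref{lem:long}(b) gives
\[
\int(1-\chi_R)P_n\geq M_{R,n}a_n-b_{R,n}\cdot h_n-CR^{-s}H_n.
\]
Combining these facts with \eqref{eq:sign}, we obtain, for any dyadic $S_1\leq S_0$,
\[
\limsup_{R\to\infty}\,\limsup_{n\to\infty}\,\frac1{H_n}\sum_{S_1\leq S<R}\int\rho_SP_n\leq0,
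\]
where $R$ is dyadic. On any fixed ball we have $D_n\geq-o(1)a_n$. So, by Lemma \ref{lem:loss}, $\int\rho_S(P_n)_-\leq o(1)(\int\rho_S(P_n)_++H_n)$ for each fixed $S$. It follows that $H_n^{-1}\int\rho_S(P_n)_+\to0$ for every dyadic $S$.

On a compact subset of $\{u\neq0\}$ we have $(P_n)_+\geq c'(D_n)_+$ for large $n$, with $c'>0$ depending on the set. Since $D_n/H_n\to1-\partial_eu$ in distributions, $\partial_eu=1$ almost everywhere in $\{u\neq0\}$. As $|\nabla u|\leq1$, this means $\nabla u=e\one_{\{u\neq0\}}$ almost everywhere. So $u$ is a non-decreasing function of $e\cdot x$. Because $\nabla u(0)=e$, it vanishes only where $e\cdot x=0$. Hence $u=e\cdot x$.
\end{proof}

We now remove the assumption of $C^{1,\gamma}$-regularity by passing to a scale at which the solution is flat. Let $\eps_0,R_0$ be the constants of Proposition \ref{prop:flat} for $A=10$.

\begin{prop}\label{prop:alt}
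There is $\delta\in(0,1/R_0)$, depending only on the data, such that the following holds. Let $u$ be a solution in $B_{1/\delta}$ with $u(0)=0$, $|u(x)|\leq\jb x^{1+\nu}$ in $\Rd$ and $\Lip(u,B_{1/\delta})\leq1$. Then
\[
\Lip(u,B_1)\leq1-\delta\qquad\text{or}\qquad\|\nabla u\|_{C^{0,\gamma}(B_1)}\leq2.
\]
\end{prop}

\begin{proof}
Otherwise there are counterexamples $u_n$ for $\delta=1/n$. By Proposition \ref{prop:flat}, no subsequence converges locally uniformly to a linear function of slope one. Choose points of differentiability $x_n\in B_1$ such that, along a subsequence, $\xi_n=\nabla u_n(x_n)\to e$ with $|e|=1$. For $r\in(0,1]$ set
\[
u_{n,r}(x)=\frac{u_n(x_n+rx)-u_n(x_n)}r,\qquad\Delta_n(r)=\|u_{n,r}-\xi_n\cdot x\|_*.
\]
All $u_{n,r}$ satisfy \eqref{eq:G} with $A=10$. Thus $\Delta_n$ is continuous and $\Delta_n(r)\to0$ as $r\to0$. On the other hand, $\liminf_n\Delta_n(1)>0$. So there are $\eps\in(0,\eps_0/2)$ and, for large $n$, radii $r_n$ with $\Delta_n(r_n)=\eps$. By Proposition \ref{prop:flat}, the functions $u_{n,r_n}$ satisfy the assumptions of Lemma \ref{lem:smp}. Hence $\Delta_n(r_n)\to0$, a contradiction.
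\end{proof}

\section{H\"older continuity of the gradient}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for bounded solutions]
By scaling, let $u$ be a solution in $B_1$ with $|u|\leq1$ in $\Rd$. Proposition \ref{prop:lip}, applied on small balls, gives $\Lip(u,B_{3/4})\leq C_0$, where we may assume $C_0\geq8$. Fix $x_0\in B_{1/2}$. Then $|u(x)-u(x_0)|\leq C_0|x-x_0|$ in $\Rd$. Choose $\alpha\in(0,\nu]$ with $\delta^\alpha\geq1-\delta$, and set $r_j=\delta^j/4$ and $L_j=C_0\delta^{j\alpha}$. Suppose that
\begin{align}\label{eq:ind}
\Lip(u,B_{r_i}(x_0))\leq L_i\quad\text{for }0\leq i\leq j,
\end{align}
which is true for $j=0$. Consider
\[
\tilde u(x)=\frac{u(x_0+r_{j+1}x)-u(x_0)}{r_{j+1}L_j}.
\]
Then $\Lip(\tilde u,B_{1/\delta})\leq1$. We have $|\tilde u(x)|\leq\delta^{-i\alpha}|x|$ for $|x|<\delta^{-i-1}$ and $0\leq i\leq j$, and $|\tilde u(x)|\leq\delta^{-j\alpha}|x|$ everywhere. Hence $|\tilde u(x)|\leq\jb x^{1+\alpha}$. By Proposition \ref{prop:alt}, either \eqref{eq:ind} holds for $j+1$, or
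\[
[\nabla u]_{C^{0,\gamma}(B_{r_{j+1}}(x_0))}\leq2L_jr_{j+1}^{-\gamma},
\]
in which case we stop. Since $\alpha\leq\gamma$, the essential oscillation of $\nabla u$ in $B_r(x_0)$ is at most $Cr^\alpha$ for all $r\leq1/4$, whether or not the iteration stops. This proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in general]
Let $u\notin L^\infty(\Rd)$ be a solution in $B_1$ with $|u|\leq1$ in $B_1$. Since the tail is finite, for large $T$ the sets $Z=\{|u|>T\}$ and $Z'=\{4\leq|u|\leq T\}$ satisfy
\[
\int_Z\psi(y,|u|)\dd y\leq\int_{Z'}\psi(y,|u|)|y|^{-2}\dd y.
\]
The results of Sections \ref{sec:lip}--\ref{sec:max} are applied only to rescalings $v(x)=(u(x_0+rx)-t_0)/\lambda$ with $x_0\in B_{7/8}$ and $|t_0|\leq2$. Denote the rescaled sets again by $Z,Z'$, and let $\bar R=1/(8r)$. Then $v$ is a solution in $B_{\bar R}$, the sets $Z,Z'$ do not meet $B_{\bar R}$, and
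\begin{align}\label{eq:Z}
\int_Z\psi(y,|v|)\dd y\leq C\bar R^2\int_{Z'}\psi(y,|v|)|y|^{-2}\dd y,
\end{align}
where $C$ depends only on the data. We claim that those results hold for all solutions with this structure, with the growth conditions and the suprema defining $\|\cdot\|_*$, $E(R)$ and $\sigma_n$ taken off $Z$ only, and with $B_{\bar R}$ containing the ball in which the equation is assumed.

Indeed, pointwise bounds outside that ball enter the estimates of integrals in only three places. The first two are the integrals of $\psi(y,|v|)|y|^{-2}$ in \eqref{eq:useA} and \eqref{eq:useB}. By \eqref{eq:Z},
\[
\int_{Z\setminus B_{R/2}}\psi(y,|v|)|y|^{-2}\dd y\leq C\min\{1,\bar R^2/R^2\}\int_{Z'}\psi(y,|v|)|y|^{-2}\dd y.
\]
The growth conditions hold on $Z'$. So the last integral is at most $Cm$ in Lemma \ref{lem:mass} and at most $C\bar R^{-s}\M$ in Lemma \ref{lem:long}. Thus \eqref{eq:useA} and \eqref{eq:useB} remain true. The third place is the case $\eps S^\gamma<c_1$ of \eqref{eq:piece}, where the bound for $w$ is used in $B_{5S}$. We therefore add the assumption $\bar R\geq5\eps^{-1/\gamma}$ to Lemmas \ref{lem:long}(c) and \ref{lem:comp}. In the proof of Proposition \ref{prop:flat} they are used with flatness comparable to $\eps_0r^\gamma$ and $\bar R\geq(R_0-1)/r$. So this assumption holds once $R_0$ is large in terms of $\eps_0$.

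This proves the claim, with constants that depend only on the data. The preceding proof now applies, with $C_0$ depending on $T$.
\end{proof}

\section{Optimal regularity for large exponents}\label{sec:opt}

In this section $f(t)=|t|^{p-2}t$, so that $\psi(z,t)=f(t)|z|^{-d-sp}$, and $\varsigma=p-2-sp>0$. Solutions are locally Lipschitz by Theorem \ref{thm:main}. Hence the integral \eqref{eq:L} converges absolutely and is continuous in $x$, and the equation holds pointwise.

\begin{proof}[Proof of Theorem \ref{thm:opt}: regularity]
We may assume that $u$ is not constant almost everywhere in $\Rd$. Let $j$ be an integer with $1\leq j<p-1$, and set $\tau=\min\{1,p-1-j\}$. If $p$ is an even integer, let $j\geq1$ be arbitrary and $\tau=1$. By induction, it suffices to show that $u\in C^{j-1,1}_\loc$ implies $u\in C^{j,\tau}_\loc$. Constants may now depend on $u$, $j$ and the ball.

Let $B_{4r}(x_0)\Subset\Omega$, and let $v\in L^\infty(B_{4r}(x_0))$ be a derivative of $u$ of order $j$. We have $G_r\in C^{j,\tau}_\loc$. Differentiating $\L^{<r}u+G_r(x,u)=0$, we obtain for almost every $x\in B_r(x_0)$
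\begin{align}\label{eq:diff}
\int K(x,y)(v(x)-v(y))\dd y+\partial_tG_r(x,u(x))\,v(x)=g(x),
\end{align}
where $K(x,y)=\chi_r(y-x)\,\partial_t\psi(y-x,u(x)-u(y))\leq C|x-y|^{\varsigma-d}$.

We check that $g\in C^{0,\tau}$. This is clear for the terms coming from $G_r$. The others are integrals against $\chi_r(z)|z|^{-d-sp}$ of products $f^{(i)}(\delta_zu)\,\delta_zv_1\cdots\delta_zv_i$, where $2\leq i\leq j$ and $v_1,\ldots,v_i$ are derivatives of $u$ of order less than $j$. Each difference is $O(|z|)$ and is Lipschitz in $x$ uniformly in $z$. By homogeneity, the product has $C^{0,\tau}$-norm at most $C|z|^{p-2}$, which is integrable because $\varsigma>0$.

The function $\mathfrak m(x)=\int\partial_t\psi(y-x,u(x)-u(y))\dd y$ is continuous and positive, because $u$ is not constant. Let $H=|x-x'|$. Subtracting \eqref{eq:diff} at $x$ and $x'$, we get
\[
\mathfrak m(x')(v(x')-v(x))=\int\big(K(x',y)-K(x,y)\big)(v(y)-v(x))\dd y+O(H^\tau).
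\]
For $|y-x|\geq2H$ we have $|K(x',y)-K(x,y)|\leq CH^\tau|y-x|^{\varsigma-\tau-d}$. Suppose that $v\in C^{0,\theta}_\loc$ with $0\leq\theta<\tau$, where $\theta=0$ means local boundedness. Splitting the integral at $|y-x|=2H$, we see that the right-hand side is $O(H^{\min\{\tau,\theta+\varsigma/2\}})$. After finitely many steps, $v\in C^{0,\tau}_\loc$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}: optimality]
It suffices to take $d=1$, since a solution extended constantly in further variables remains a solution. Let $u$ minimize the fractional $p$-energy in $(-1,1)$ with exterior values $\sgn(x)\one_{\{|x|>2\}}$. The minimizer is unique and odd, and $|u|\leq1$. Replacing $u$ by $\sgn(x)|u|$ does not increase the energy, because $|x-y|<x+y$ for $x,y>0$. Hence $xu(x)\geq0$.

We first show that $u'(0)>0$. Near $0$, the Lipschitz constant of $\L^{<r}u$ is $O(r^\varsigma)$. So $\partial_tG_r(0,0)u'(0)+\partial_xG_r(0,0)=O(r^\varsigma)$. The term of $\partial_xG_r(0,0)$ in which $\chi_r$ is differentiated is also $O(r^\varsigma)$. Letting $r\to0$, we find
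\[
\mathfrak m(0)u'(0)=(1+sp)\int|u(y)|^{p-1}|y|^{-2-sp}\dd y>0.
\]

Suppose that $u\in C^\lambda$ near $0$ for some non-integer $\lambda>p-1$, and fix a small $r$. For $x$ near $0$ and $|z|<2r$, the quotient $\delta_zu(x)/z$ stays away from zero, is bounded in $C^{\lambda-1}$, and has $C^\lambda$-norm $O(1/|z|)$. So $f(\delta_zu)$ has $C^\lambda$-norm $O(|z|^{p-2})$. It follows that $G_r(x,u(x))=-\L^{<r}u(x)$ is of class $C^\lambda$ near $0$. Write
\[
G_r(x,u(x))=\int\phi_y(x)\dd y,\qquad\phi_y(x)=\frac{1-\chi_r(y-x)}{|y-x|^{1+sp}}\,f(u(x)-u(y)).
\]
Let $n>\lambda$ be an integer, let $\Delta_\eps^n$ be the $n$-th difference with step $\eps$, and fix $x\in\R$. Near $0$, the $C^{p-1}$-norm of $\phi_y$ is at most $C\jb y^{-1-sp}$. So the same bound holds for $\eps^{1-p}|\Delta_\eps^n\phi_y(\eps x)|$. As $\eps\to0$, the quantity $\eps^{1-p}\Delta_\eps^n\phi_y(\eps x)$ tends to zero if $u(y)\neq0$, and to $(1-\chi_r(y))|y|^{-1-sp}f(u'(0))\Delta_1^nf(x)$ if $u(y)=0$. Its integral over $y$ tends to zero. Since $u=0$ on $(1,2)$, dominated convergence gives $\Delta_1^nf\equiv0$. By homogeneity all $n$-th differences of $f$ vanish, so $f$ is a polynomial. This happens only if $p$ is an even integer.
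\end{proof}

\begin{thebibliography}{99}

\bibitem{BS25} A.~Biswas and A.~Sen, \emph{Improved H\"older regularity of fractional $(p,q)$-Poisson equation with regular data}, preprint, 2025.

\bibitem{BT25} A.~Biswas and E.~Topp, \emph{Lipschitz regularity of fractional $p$-Laplacian}, Ann. PDE \textbf{11} (2025), no.~27.

\bibitem{BLS18} L.~Brasco, E.~Lindgren and A.~Schikorra, \emph{Higher H\"older regularity for the fractional $p$-Laplacian in the superquadratic case}, Adv. Math. \textbf{338} (2018), 782--846.

\bibitem{BKO23} S.-S.~Byun, H.~Kim and J.~Ok, \emph{Local H\"older continuity for fractional nonlocal equations with general growth}, Math. Ann. \textbf{387} (2023), 807--846.

\bibitem{CKW22} J.~Chaker, M.~Kim and M.~Weidner, \emph{Regularity for nonlocal problems with non-standard growth}, Calc. Var. Partial Differ. Equ. \textbf{61} (2022), no.~227.

\bibitem{DiB83} E.~DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. \textbf{7} (1983), 827--850.

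\bibitem{DKP16} A.~Di Castro, T.~Kuusi and G.~Palatucci, \emph{Local behavior of fractional $p$-minimizers}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 1279--1299.

\bibitem{DSV19} S.~Dipierro, O.~Savin and E.~Valdinoci, \emph{Definition of fractional Laplacian for functions with polynomial growth}, Rev. Mat. Iberoam. \textbf{35} (2019), 1079--1122.

\bibitem{GL24} P.~Garain and E.~Lindgren, \emph{Higher H\"older regularity for the fractional $p$-Laplace equation in the subquadratic case}, Math. Ann. \textbf{390} (2024), 5753--5792.

\bibitem{GJS25} D.~Giovagnoli, D.~Jesus and L.~Silvestre, \emph{$C^{1+\alpha}$ regularity for fractional $p$-harmonic functions}, arXiv:2509.26565.

\bibitem{GJS26} D.~Giovagnoli, D.~Jesus and L.~Silvestre, \emph{H\"older gradient estimates for fractional $p$-caloric functions}, arXiv:2609.20097.

\bibitem{IL90} H.~Ishii and P.-L.~Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differ. Equations \textbf{83} (1990), 26--78.

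\bibitem{KKL19} J.~Korvenp\"a\"a, T.~Kuusi and E.~Lindgren, \emph{Equivalence of solutions to fractional $p$-Laplace type equations}, J. Math. Pures Appl. \textbf{132} (2019), 1--26.

\bibitem{Lie91} G.~M.~Lieberman, \emph{The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations}, Commun. Partial Differ. Equations \textbf{16} (1991), 311--361.

\bibitem{RS00} H.~Reiter and J.~D.~Stegeman, \emph{Classical harmonic analysis and locally compact groups}, 2nd ed., Oxford University Press, 2000.

\bibitem{Sav07} O.~Savin, \emph{Small perturbation solutions for elliptic equations}, Commun. Partial Differ. Equations \textbf{32} (2007), 557--578.

\bibitem{Sch26} L.~Schleef, \emph{H\"older regularity for nonlocal equations governed by measures and non-standard growth}, arXiv:2608.28336.

\bibitem{Ser15} J.~Serra, \emph{Regularity for fully nonlinear nonlocal parabolic equations with rough kernels}, Calc. Var. Partial Differ. Equ. \textbf{54} (2015), 615--629.

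\bibitem{Ura68} N.~N.~Ural'tseva, \emph{Degenerate quasilinear elliptic systems}, Zap. Nauchn. Sem. LOMI \textbf{7} (1968), 184--222.

\end{thebibliography}

\end{document}
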